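\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}

\title[Random Lorentz gases at fixed density]{Finite diffusivity and large deviations of the current in random Lorentz gases.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a particle moving among random fixed obstacles at a fixed density, in dimension $d\ge2$. For gases made of independent cells, under a backscattering condition, we show first that the resistance of a slab grows at least linearly with its width and that the mean square displacement is at most of order $t$. The condition holds at every density for the Poisson gas resampled in each cell, and it holds for a planar periodic gas with small random impurities. Next we prove, for the first of these gases, a full large deviations principle for the current. Finally we show that the Poisson gas itself is sub-ballistic at every density.
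\end{abstract}
\maketitle

\section{Introduction}

In \cite{LMZ}, Lefevere, Mariani and Zambotti replaced the surroundings of a particle in a deterministic collisional system by walls that return it with a fresh random velocity. They computed the variance of the current and proved a large deviations principle. Their lower bound rests on the fact that a wall can emit a very slow particle at no exponential cost, which switches the current off for any prescribed fraction of the time (see also \cite{LMZ2}). Here we use the same picture for a system with no noise, the random Lorentz gas. The role of the wall is played by a layer of obstacles that the particle has not yet met.

The basic open problem for this gas is to prove normal diffusion at a fixed density. The planar periodic gas with finite horizon diffuses \cite{BS} and satisfies a large deviations principle near the mean \cite{RY}. With infinite horizon it is superdiffusive \cite{SV}. For Poisson obstacles, the linear Boltzmann equation \cite{G,Sp,BBS}, Fick's law \cite{BNPP} and Brownian motion \cite{LT} have been derived in limits where the volume fraction vanishes. For gases made of independent cells, one knows recurrence for topologically typical configurations \cite{Le} and loss of memory for modified dynamics \cite{AL,DL1}; see the survey \cite{DL2}. Apart from regimes in which the particle is trapped, we know of no published proof that the diffusion coefficient of such a random gas is finite at a fixed density.

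We prove this for gases made of independent cells which satisfy a backscattering condition. If $X_t$ is the position of the particle and $T(L)$ is the flux transmitted by a slab of width $L$, we obtain
\begin{equation}\label{main}
\bE\Big[\max_{s\le t}|X_s-X_0|^2\Big]\le C(1+t),\qquad T(L)\le \frac CL .
\end{equation}
The condition holds for the Poisson gas resampled independently in each cell, at every density and in every dimension $d\ge2$. It also holds for a square array of discs with small random impurities, at every concentration. For the first family we prove in addition that the current $(X_t-X_0)\cdot e_1/t$ satisfies a full large deviations principle with a convex rate function. For the Poisson gas itself, whose balls straddle the cell boundaries, we do not reach \eqref{main}. We show that, at every density,
\begin{equation}\label{mainP}
\bE|X_t-X_0|\le \frac{Ct}{\log t},\qquad t\ge2 .
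\end{equation}
We prove no diffusive lower bound. None holds in this generality, since at high density the particle is trapped.

The usual obstacle is the control of recollisions, and we never estimate them. The trajectories that cross a slab form a set of positive measure. One more layer joins them in pairs and sends them back, and by the Cauchy--Schwarz inequality the flux lost in this way is at least a multiple of $T(L)^2$. This resembles the decay of annihilating random walks \cite{BG}. The closest deterministic result we know is Li's polynomial bound for the range of trajectories in the mirror model on a cylinder \cite{Li}. For the large deviations we concatenate pieces of trajectory, as is done for random walks in random environment \cite{V} and for renewal processes \cite{Z}. We then fill the remaining time with the slow particle of \cite{LMZ}, so that no smoothness of the cumulant generating function is needed.

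\section{From a random billiard to a particle between walls.}

\subsection{Deterministic dynamics.}
Let $d\ge2$ and $C_z=z+[0,1]^d$ for $z\in\Z^d$. The cell $C_z$ contains an obstacle $O_z$, which is a finite, possibly empty, union of sets $B\cap C_z$ with $B$ a closed ball. The sets $O_z-z$ are independent and identically distributed, and $\E$ is the expectation over them. A particle moves at unit speed outside $O=\bigcup_zO_z$ and is reflected specularly on $\partial O$.

We write $dv$ for the surface measure on the unit sphere $S$, and $|S|$ for its mass. Outside a null set the flow is defined for all times, is reversible and preserves $dx\,dv$, see \cite[Chapter 6]{CFS}. (Infinitely many collisions in a finite time are excluded by Poincar\'e recurrence for the collision map.)

Under $\bP$, with expectation $\bE$, the environment, the position $X_0$ and the velocity $V_0$ are independent, with $X_0$ uniform in $C_0$ and $V_0$ uniform in $S$. If $X_0\in O$ the particle stays at rest. The velocity process is then stationary. The time-integrated current is
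\[
J[0,t]:=(X_t-X_0)\cdot e_1 .
\]
Running the flow for a time $t$ and reversing the velocity shows that $J[0,t]$ and $-J[0,t]$ have the same law.

\medskip
\noindent{\it Example 1.} Fix $\rho,r>0$. For each $z$ take an independent Poisson process of intensity $\rho$ in $\R^d$, and let $O_z$ be the intersection with $C_z$ of the union of the balls of radius $r$ around its points. We only use the following property of this gas.

\smallskip
\noindent{\bf (A)} {\it There are $p,r>0$ such that $O_0$ is empty with probability at least $p$, and for all measurable $\Psi\ge0$}
\[
\E\,\Psi(O_0)\ge p\int_{\operatorname{dist}(y,C_0)<r}\Psi\big(B(y,r)\cap C_0\big)\,dy .
\]

\medskip
\noindent{\it Example 2.} Let $d=2$ and put a disc of radius $R<1/2$ at each point of $\Z^2$. In each cell, independently and with probability $p\in(0,1]$, add a disc of radius $r$. Its center is uniform among the positions for which it lies in the cell and does not meet the fixed discs. Here all obstacles are whole, disjoint discs, as in the gases of \cite{Le}. For $p=0$ one recovers the superdiffusive gas of \cite{SV}.

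\subsection{A particle confined between two walls.}
We call the plane $\{x_1=0\}$ the wall, and the set $\{k<x_1<k+1\}$ the layer $k$. Let $\Sigma$ be the set of states $\xi=(q,v)$ with $q$ on the wall and $v_1>0$. It carries the flux measure $\mu(d\xi)=v_1\,dq\,dv$. Let $F$ be the face of $C_0$ in the wall and $\Sigma_F$ the set of states with $q\in F$. For a random function $f$ on $\Sigma$ we set
\[
\langle f\rangle:=\E\int_{\Sigma_F}f\,d\mu .
\]
We use the same notation on the parallel planes.

We refer to the following standard facts as Liouville's theorem. Following trajectories from one plane to another preserves $\mu$. Following them for a time $s$ turns $\mu(d\xi)\,ds$ into $dx\,dv$, as long as no point is counted twice. These correspondences commute with the lattice translations parallel to the wall. By stationarity, they therefore also preserve mean measures per unit area.

Follow the trajectory arriving at $\xi\in\Sigma$ backwards in time, and let $\sigma(\xi)\le\infty$ be the time it takes to return to the wall. We set $\sigma(\xi)=0$ if $q$ belongs to an obstacle of layer $-1$. Let $h_L(\xi)$ be the indicator that this backward trajectory reaches $\{x_1=-L\}$ before time $\sigma(\xi)$. Both $\sigma$ and $h_L$ depend only on the cells to the left of the wall. The {\it transmission} of a slab of $L$ layers is
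\[
T(L):=\langle h_L\rangle .
\]
If reservoirs with phase space densities $n_-$ and $n_+$ are placed on the two sides of the slab, the mean stationary current per unit area is $(n_--n_+)T(L)$.

\subsection{Reflection by one layer.}
Let the particle enter layer $0$ in the state $\xi$. If it comes back to the wall before reaching $\{x_1=1\}$, at the point $q'$ with velocity $-v'$, we set $\cR\xi:=(q',v')$. This includes an immediate reflection on a flat part of an obstacle. The map $\cR$ depends only on layer $0$. By reversibility, it is a $\mu$-preserving involution of the set $\cD$ of those $\xi\in\Sigma_F$ for which $\cR\xi$ is defined and lies in $\Sigma_F$. Hence the form
\[
\cB(f,g):=\E\int_{\cD}f(\xi)\,g(\cR\xi)\,\mu(d\xi),
\]
where the expectation is over layer $0$ alone, is symmetric.

Fix a set $\Gamma\subset F$ such that $F\setminus\Gamma$ is almost surely contained in $O_{-e_1}$. We take $\Gamma=F$ under (A), and the gap between the two fixed discs in Example 2. Our backscattering condition is the following.

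\smallskip
\noindent{\bf (B)} {\it There is $\kappa>0$ such that, for all measurable $h\ge0$ on $\Sigma_F$ vanishing for $q\notin\Gamma$,}
\[
\cB(h,h)\ge\kappa\Big(\int_{\Sigma_F}h\,d\mu\Big)^2,
\]
{\it and the same holds when $e_1$ is replaced by any of the vectors $\pm e_i$.}

\smallskip
Suppose that $h\ge0$ is random, depends only on the cells to the left of the wall, and vanishes where $\sigma=0$. Then (B), independence and Jensen's inequality give
\begin{equation}\label{B}
\E\,\cB(h,h)\ge\kappa\langle h\rangle^2 .
\end{equation}

To check (B) we describe a ball by the collision it produces, a change of variables that goes back to \cite{G}. The next lemma is proved in the appendix.

\begin{lemma}\label{coll}
Fix $r>0$, $x_0\in\R^d$ and $v\in S$. For $s\in\R$ and $v'\in S\setminus\{-v\}$ set
\[
x=x_0+sv,\qquad y=x+r\,\frac{v+v'}{|v+v'|}.
\]
The ball $B(y,r)$ meets the half-lines $x-\R_+v$ and $x-\R_+v'$ only at $x$, where it turns the velocity $v$ into $-v'$. The map $(s,v')\mapsto y$ is injective and
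\begin{equation}\label{dy}
dy=b(v,v')\,ds\,dv',\qquad b(v,v'):=\Big(\frac r2\Big)^{d-1}\Big(\frac{|v+v'|}2\Big)^{3-d}.
\end{equation}
There is $b_0=b_0(r,d)>0$ such that, for all $U\subset\R^d$ of finite positive volume and all $H\ge0$,
\begin{equation}\label{CS}
\int_U\iint b(v,v')H(x,v)H(x,v')\,dv\,dv'\,dx\ge\frac{b_0}{|U|}\Big(\int_U\int H\,dv\,dx\Big)^2 .
\end{equation}
\end{lemma}

\begin{prop}\label{AB}
Property {\rm(A)} implies {\rm(B)}. In Example 2, {\rm(B)} holds for all $r<r_0(R)$, with $\kappa=c(R,r)\,p$ and $c(R,r)>0$.
\end{prop}

\begin{proof}
Example 2 is treated in the appendix. Assume (A). It is invariant under the symmetries of the cube, so it is enough to consider $e_1$. Let $U$ be the union of the $N=3^{d-1}$ cells of layer $0$ that meet $C_0$. Set $H(q+sv,v):=h(q,v)$ for $(q,v)\in\Sigma_F$ and $0<s<1$, and $H:=0$ elsewhere. Then $H$ is supported in $U\times S$ and $\iint H\,dx\,dv=\int h\,d\mu$.

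Suppose that $(x,v)$ and $(x,v')$ arise in this way from $\xi$ and $\xi'$, with $x$ interior to a cell. Suppose also that the obstacle of this cell is cut from the single ball of Lemma \ref{coll}, and that the other cells of $U$ are empty. The particle entering at $\xi$ then flies to $x$ and returns along the second ray, so that $\cR\xi=\xi'$. For a given $\xi$, distinct pairs $(s,v')$ give distinct centers $y$. By (A) and \eqref{dy},
\begin{align*}
\cB(h,h)&\ge p^N\int_{\Sigma_F}\mu(d\xi)\,h(\xi)\int_0^1ds\int b(v,v')H(q+sv,v')\,dv'\\
&=p^N\int_U\iint b(v,v')H(x,v)H(x,v')\,dv\,dv'\,dx .
\end{align*}
Now \eqref{CS} gives (B) with $\kappa=p^Nb_0/N$.
\end{proof}

\section{Fluctuations and large deviations of the current.}

We begin with the stationary current, for which the argument is simplest. The variance is treated by a weighted form of the same argument.

\subsection{The current between two reservoirs.}

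\begin{prop}\label{ohm}
Under {\rm(B)}, $T(L)-T(L+1)\ge\kappa T(L)^2$ for all $L\ge1$. In particular
\[
T(L)\le\frac1{\kappa(L-1)},\qquad L\ge2 .
\]
\end{prop}

\begin{proof}
Consider the trajectories crossing the slab $\{-L<x_1<1\}$ from left to right, and label each by its first arrival at the wall. By Liouville's theorem, $T(L+1)$ is the mean measure of the $\xi\in\Sigma_F$ with $h_L(\xi)=1$ whose continuation reaches $\{x_1=1\}$ before $\{x_1=-L\}$.

If $\xi\in\cD$ and $h_L(\cR\xi)=1$, the continuation is reflected by layer $0$ and then runs down to $\{x_1=-L\}$. Such a state does not contribute to $T(L+1)$. By \eqref{B},
\[
T(L)-T(L+1)\ge\E\,\cB(h_L,h_L)\ge\kappa T(L)^2 .
\]
As long as $T(L+1)>0$, this gives $1/T(L+1)\ge1/T(L)+\kappa$.
\end{proof}

\subsection{Variance of the current in equilibrium.}
For $k\ge1$, let $\tau_k\le\infty$ be the first time at which the particle reaches $\{x_1=k\}$.

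\begin{theorem}\label{var}
Under {\rm(B)}, for all $t>0$,
\[
\bE\Big[\max_{s\le t}|X_s-X_0|^2\Big]\le4d+\frac{16\,e\,d}{\kappa|S|}\,t .
\]
In particular, the Green--Kubo integrals
\[
\frac1{2t}\,\bE\big[J[0,t]^2\big]=\int_0^t\Big(1-\frac st\Big)\,\bE\big[(V_0\cdot e_1)(V_s\cdot e_1)\big]\,ds
\]
are bounded uniformly in $t$.
\end{theorem}

\begin{proof}
Let $\eta=1/t$ and $P_k:=|S|\,\bE[e^{-\eta\tau_k}]$. Since the speed is one, $P_k\le|S|e^{-\eta(k-1)}$. For $\xi\in\Sigma$ and $k\ge1$ set
\[
\alpha_k(\xi):=\int_0^{\sigma(\xi)}e^{-\eta s}\,\one\{\text{the backward trajectory of $\xi$ is in layer $-k$ at time $s$}\}\,ds .
\]
These functions depend only on the cells to the left of the wall, and
\[
\alpha:=\sum_{k\ge1}\alpha_k=\frac{1-e^{-\eta\sigma}}\eta .
\]

Translate the system by $-ke_1$, so that the particle starts in layer $-k$. Describe an initial condition by its first arrival $\xi$ at the wall and the time $s<\sigma(\xi)$ needed to get there. Liouville's theorem gives
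\[
P_k=\langle\alpha_k\rangle,\qquad P_{k+1}=\langle\alpha_k\,e^{-\eta w}\rangle,
\]
where $w(\xi)\le\infty$ is the further time needed to reach $\{x_1=1\}$.

If $\xi\in\cD$, the particle is reflected by layer $0$ and then spends the time $\sigma(\cR\xi)$ to the left of the wall. Thus $w(\xi)\ge\sigma(\cR\xi)$, that is, $1-e^{-\eta w(\xi)}\ge\eta\,\alpha(\cR\xi)$. It follows that
\begin{equation}\label{loss}
P_k-P_{k+1}\ge\eta\,\E\,\cB(\alpha_k,\alpha).
\end{equation}

Put $h=\sum_kk\alpha_k$ and $f=\sum_kk^2\alpha_k$. By the Cauchy--Schwarz inequality $h^2\le f\alpha$. Hence, for any two states,
\[
f(\xi)\alpha(\xi')+\alpha(\xi)f(\xi')\ge2\sqrt{(f\alpha)(\xi)\,(f\alpha)(\xi')}\ge2h(\xi)h(\xi').
\]
As $\cB$ is symmetric, $\cB(f,\alpha)\ge\cB(h,h)$. Multiply \eqref{loss} by $k^2$, sum by parts and apply \eqref{B}:
\[
2\langle h\rangle\ge\sum_{k\ge1}(2k-1)P_k=\sum_{k\ge1}k^2(P_k-P_{k+1})\ge\eta\,\E\,\cB(h,h)\ge\eta\kappa\langle h\rangle^2 .
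\]
Since $\langle h\rangle=\sum_kkP_k$ is finite, $\langle h\rangle\le2t/\kappa$. Therefore $\sum_k(2k-1)P_k\le4t/\kappa$.

Let $K$ be the number of $k\ge1$ with $\tau_k\le t$. We have $\bP(\tau_k\le t)\le eP_k/|S|$, and so
\[
\bE[K^2]=\sum_{k\ge1}(2k-1)\,\bP(\tau_k\le t)\le\frac{4et}{\kappa|S|}.
\]
Finally $0\le\max_{s\le t}J[0,s]\le K+1$ and $(K+1)^2\le2K^2+2$. Summing over the $2d$ directions $\pm e_i$ proves the bound. The formula for the variance follows from stationarity.
\end{proof}

\subsection{Re-emission and slow particles.}
In the rest of this section we assume (A). The next lemma says that three unexplored layers act, with positive probability, like a wall of \cite{LMZ}. They forget the incoming state and emit the particle according to the flux measure.

\begin{lemma}\label{emit}
There are $c_0>0$ and $t_0\ge3$ with the following property. Let the particle enter layer $0$ at $\xi$. Let $\cA$ be the event that it reaches $\{x_1=3\}$ within time $t_0$, with $x_1$ increasing, and let $\zeta$ be its arrival state translated by $-3e_1$. For $\mu$-almost every $\xi$, and all measurable $g\ge0$ on $\Sigma$ invariant under the lattice translations of the wall,
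\[
\E\big[g(\zeta)\,\one_{\cA}\big]\ge c_0\int_{\Sigma_F}g\,d\mu .
\]
\end{lemma}

\begin{proof}
We may assume that $\xi=(q,v)\in\Sigma_F$ and that its ray lies in no face of a cell. Take $(q',w)\in\Sigma_F$, $s,s'\in(0,1)$ and $m\in\{-100,0,100\}$, and put
\[
x=q+sv,\qquad x'=q'+3e_1+me_2-s'w,\qquad \ell=|x'-x|,\qquad u=\frac{x'-x}\ell .
\]
The point $x$ is in layer $0$ and $x'$ is in layer $2$. Almost surely both are interior to cells.

In the cell of $x$ put the ball of Lemma \ref{coll} that turns $v$ into $u$ at $x$. In the cell of $x'$ put the ball that turns $u$ into $w$ at $x'$. Leave empty all other cells of the layers $0,1,2$ within distance $200\sqrt d$ of $C_0$. Each of the two obstacles stays in its own layer and meets the two adjacent segments only at their common end. So the particle follows the broken line through $x$ and $x'$. The event $\cA$ occurs for a $t_0$ depending only on $d$, and $\zeta=(q'+me_2,w)$.

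Let $y,y'$ be the two centers. We apply \eqref{dy} twice and use $dx'=\ell^{d-1}d\ell\,du$ and $dx'\,dw=\mu(dq'\,dw)\,ds'$. This gives
\[
dy\,dy'=b(v,-u)\,b(u,-w)\,\ell^{1-d}\,ds\,ds'\,\mu(dq'\,dw).
\]
Distinct values of the parameters give distinct trajectories, and $\ell$ is bounded. By (A), it remains to bound $b(v,-u)\,b(u,-w)$ from below for at least one value of $m$.

For $d\ge3$ we always have $b\ge(r/2)^{d-1}$. For $d=2$ the product equals $r^2|v-u|\,|u-w|/16$. The slope $u_2/u_1$ lies in $(-3,3)$ for $m=0$, and beyond $\pm97/3$ for $m=\pm100$. So the three directions $u$ are at mutual distance greater than $1/5$. One of them is at distance at least $1/10$ from both $v$ and $w$.
\end{proof}

Let $\beta(L,t)$ be the mean measure of the $\xi\in\Sigma_F$ for which the particle entering at $\xi$ reaches $\{x_1=L\}$ within time $t$, before returning to the wall. Let $\cF_k$ be generated by $(X_0,V_0)$ and the cells in $\{x_1\le k\}$.

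\begin{lemma}\label{steps}
There is $c_1>0$ such that, for all integers $k,L\ge1$ and all $t\ge1$, almost surely on $\{\tau_k<\infty\}$,
\begin{gather}
\bP\big(\tau_{k+3+L}\le\tau_k+t_0+t\,\big|\,\cF_k\big)\ge c_0\,\beta(L,t),\label{fast}\\
\bP\big(k\le X_s\cdot e_1<k+4\ \text{ for all }s\in[\tau_k,\tau_k+t]\,\big|\,\cF_k\big)\ge c_1t^{-d}.\label{slow}
\end{gather}
\end{lemma}

\begin{proof}
The time $\tau_k$ and the arrival state are $\cF_k$-measurable. The law of that state is absolutely continuous by Liouville's theorem, and the cells beyond the plane are independent of $\cF_k$. So Lemma \ref{emit} applies to the layers $k,k+1,k+2$. For \eqref{fast}, let $g(\zeta)$ be the probability that the particle entering at $\zeta$ makes the crossing in the definition of $\beta(L,t)$.

For \eqref{slow}, let $g(\zeta)$ be the probability that it stays in its first layer for a time $t$. We must show that $\int_{\Sigma_F}g\,d\mu\ge ct^{-d}$. Put $\delta=\min(1,r)/(4\sqrt d)$ and $a=(0,0,\frac12,\dots,\frac12)$. By (A), the following event has positive probability. The cell $C_0$ is empty, and the obstacles of $C_{-e_2}$ and $C_{e_2}$ are cut from single balls centered within $r/2$ of $a$ and of $a+e_2$ respectively.

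On this event the two faces $\{x_2=0\}$ and $\{x_2=1\}$ of $C_0$ are flat mirrors in the region $0\le x_1\le\delta$, $|x_i-\frac12|\le\delta$ for $i\ge3$. Consider the states of $\Sigma_F$ with
\[
0<v_1<\frac\delta t,\qquad |v_i|<\frac\delta{2t},\qquad\Big|q_i-\frac12\Big|<\frac\delta2\qquad(i\ge3).
\]
Such a particle bounces between the mirrors, which change only the sign of $v_2$. It therefore stays in this region for a time $t$. These states have $\mu$-measure at least $ct^{-2}t^{-(d-2)}$.
\end{proof}

The particle in \eqref{slow} is the slow tracer of \cite{LMZ}. Its speed is one, but its velocity along the current is of order $1/t$.

\subsection{Large deviations of the current.}
Let $\cK\subset\R^2$ be the closed convex hull of the origin and of the points
\begin{equation}\label{points}
\Big(\frac{L+3}{t+t_0},\ -\frac{\log(c_0\beta(L,t))}{t+t_0}\Big),\qquad L\ge1,\quad\beta(L,t)>0 .
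\end{equation}
Since $\beta(L,t)>0$ forces $t\ge L$, and $c_0\beta(L,t)\le1$ by \eqref{fast}, we have $\cK\subset[0,1]\times[0,\infty)$. Define
\[
I(j):=\inf\{a:(|j|,a)\in\cK\},\qquad j\in\R .
\]
This function is even, convex and lower semicontinuous. It vanishes at $0$, is nondecreasing on $[0,\infty)$ and is infinite outside $[-1,1]$.

\begin{theorem}\label{ldp}
Under {\rm(A)}, the law of $J[0,t]/t$ satisfies a large deviations principle with speed $t$ and rate $I$. That is, for every Borel set $A\subset\R$,
\[
-\inf_{\mathring A}I\le\varliminf_{t\to\infty}\frac1t\log\bP\Big(\frac{J[0,t]}t\in A\Big)\le\varlimsup_{t\to\infty}\frac1t\log\bP\Big(\frac{J[0,t]}t\in A\Big)\le-\inf_{\overline A}I .
\]
\end{theorem}

\begin{proof}
{\it Upper bound.} Let $j>0$, let $t$ be large and put $L=\lfloor jt\rfloor-1$. If $J[0,t]\ge jt$, then $\tau_{L+1}\le t$. Consider the last departure from $\{x_1=1\}$ before $\tau_{L+1}$. Up to a translation, its state is one of those counted by $\beta(L,t)$, and it lies over one of at most $(2t+3)^{d-1}$ faces.

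The initial conditions that pass through a set of such states during $[0,t]$ have measure at most $t$ times its $\mu$-measure. Hence
\[
\bP\big(J[0,t]\ge jt\big)\le\frac{t(2t+3)^{d-1}}{|S|}\,\beta(L,t)\le Ct^d\exp\Big(-(t+t_0)\,I\Big(\frac{L+3}{t+t_0}\Big)\Big).
\]
By lower semicontinuity, the exponential rate is at most $-I(j)$. The symmetry of the law of $J[0,t]$ and the monotonicity of $I$ give the bound for all closed sets.

\smallskip
{\it Lower bound.} Let $(j_i,a_i)$ be finitely many points \eqref{points}, with parameters $(L_i,t_i)$. Let $(j,a)=\sum_i\lambda_i(j_i,a_i)$ with $\lambda_i\ge0$ and $\sum_i\lambda_i\le1$. Set
\[
N_i=\Big\lfloor\frac{\lambda_i(t-2)}{t_i+t_0}\Big\rfloor,\qquad k=1+\sum_iN_i(L_i+3)=jt+O(1).
\]
Since $C_0$ can be empty, $\bP(\tau_1\le2)>0$. Applying \eqref{fast} $N_i$ times for each $i$, we get
\[
\bP(\tau_k\le t)\ge c\prod_i\big(c_0\beta(L_i,t_i)\big)^{N_i}\ge c\,e^{-at}.
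\]
By \eqref{slow}, the particle can then be held between $\{x_1=k\}$ and $\{x_1=k+4\}$ until time $t$. Thus, with constants independent of $t$,
\[
\bP\big(|J[0,t]-jt|\le C\big)\ge c\,t^{-d}e^{-at}.
\]
The points $(j,a)$ of this form are dense in $\cK$. This gives the lower bound at every point of $[0,\infty)$ where $I$ is finite, and symmetry gives it on the negative half-line.
\end{proof}

The rate function is not trivial. A row of $L$ empty cells gives $\beta(L,L+d)\ge cp^LL^{1-d}$, whence $I(j)\le|j|\log(1/p)$ on $[-1,1]$. In the other direction, crossing four layers takes time at least $4$. By \eqref{slow} it takes time at least $5$ with conditional probability bounded below. The Azuma--Hoeffding inequality then shows that $I>0$ near $\pm1$. We do not know whether $I$ vanishes only at $0$, or whether it has affine parts as in \cite{LMZ}.

\section{The Poisson gas.}

Let now $O$ be the union of the whole balls of radius $1$ centered at the points of a Poisson process $\omega$ of intensity $\rho>0$ in $\R^d$. The measure $\bP$ is defined as before. For real $L>0$, let $T(L)$ be the mean measure of the $(q,v)\in\Sigma_F$, $q\notin O$, whose trajectory reaches $\{x_1=L\}$ before returning to the wall.

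Balls that the particle has already met may now protrude beyond a plane and turn it back before it reaches unexplored ground. We control this effect only through Liouville's theorem, which is why the bound is weaker.

\begin{theorem}\label{poisson}
For all $d\ge2$ and $\rho>0$ there is $C$ such that $T(L)\le C/\log L$ for $L\ge2$, and \eqref{mainP} holds. In particular $X_t/t\to0$ almost surely.
\end{theorem}

\begin{proof}
Fix $L\ge1$ with $T:=T(L)>0$. Split $\omega$ into the set $\omega'$ of centers with $y_1\le L+1$ and the remainder $\omega''$. The balls of $\omega'$ lie in $\{x_1\le L+2\}$ and those of $\omega''$ lie in $\{x_1>L\}$.

In the environment $\omega'$ alone, let $\gamma_\xi$ be the trajectory of $\xi\in\Sigma$, stopped when it leaves $\{0<x_1<L+4\}$. Let $\theta(\xi)$ be the time it spends in $\{L-1<x_1<L+4\}$. By Liouville's theorem, $\gamma_\xi$ has finite length for almost every $\xi$, and $\langle\theta\rangle\le5|S|$.

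Call $\xi$ {\it good} if $\gamma_\xi$ reaches $\{x_1=L\}$ and $\theta(\xi)\le10|S|/T$. The two environments give the same motion up to that plane. By Markov's inequality, the good states therefore have mean measure at least $T/2$.

Let $N_\xi$ be the set of points $y$ with $y_1>L+1$ within distance $1$ of $\gamma_\xi$. Take a maximal family of times, at mutual distance at least $1$, at which $\gamma_\xi$ is in $\{x_1\ge L\}$. Each of them is preceded by a unit interval counted in $\theta(\xi)$, so there are at most $\theta(\xi)$ of them. The balls of radius $2$ around the corresponding positions cover $N_\xi$. For good $\xi$ we thus have $|N_\xi|\le C_1/T$, with $C_1$ depending only on $d$. Put $\pi:=e^{-\rho C_1/T}$. One of the following two cases occurs.

\smallskip
{\it The good states that return to the wall have mean measure at least $T/4$.} Given $\omega'$, with probability at least $\pi$ no point of $\omega''$ lies in $N_\xi$, and then $\gamma_\xi$ is the true trajectory. It reaches $\{x_1=L\}$ but not $\{x_1=L+4\}$. Hence
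\[
T(L)-T(L+4)\ge\pi T/4 .
\]

\smallskip
{\it The good states that leave through $\{x_1=L+4\}$ have mean measure at least $T/4$.} Their paths are straight in $\{x_1>L+2\}$. Let $H(x,v)$ be the indicator that $L+3<x_1<L+4$ and that $(x,v)$ lies on such a path. Each path spends time at least $1$ in this band. With $U=[L+3,L+4]\times[0,1]^{d-1}$ we get
\[
\E\int_U\int H\,dv\,dx\ge T/4 .
\]

Suppose that $(x,v)$ and $(x,v')$ lie on two such paths $\gamma_\xi$ and $\gamma_{\xi'}$, and let $y$ be as in Lemma \ref{coll}. Since $v_1,v_1'>0$, we have $y_1>L+3$, and so $B(y,1)\subset\{x_1>L+2\}$. This ball meets the parts of the two paths leading to $x$ only at $x$.

If $y\in\omega''$ and no other point of $\omega''$ lies in $N_\xi\cup N_{\xi'}$, the true trajectory follows $\gamma_\xi$ to $x$ and returns to the wall along $\gamma_{\xi'}$. For a given $\xi$ at most one $y$ does this, namely the first center of $\omega''$ whose ball is hit. We now use the Mecke formula \cite[Theorem 4.1]{LP},
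\[
\E\sum_{y\in\omega''}\Psi(y,\omega''\setminus\{y\})=\rho\int_{y_1>L+1}\E\,\Psi(y,\omega'')\,dy,\qquad\Psi\ge0 .
\]
Together with \eqref{dy}, Liouville's theorem, \eqref{CS} and Jensen's inequality, it gives
\[
T(L)-T(L+4)\ge\rho\pi^2\,\E\int_U\iint b(v,v')H(x,v)H(x,v')\,dv\,dv'\,dx\ge\rho\pi^2b_0\,(T/4)^2 .
\]

\smallskip
Since $T\ge e^{-1/T}$, in both cases
\[
T(L)-T(L+4)\ge c\,e^{-C/T(L)},
\]
with $c,C>0$ depending only on $d$ and $\rho$. The function $T$ is nonincreasing. If $T(4n+1)\ge\varepsilon$, summation gives $nc\,e^{-C/\varepsilon}\le\mu(\Sigma_F)$. This is the bound on $T$.

Let $\chi_s$ be the indicator that, after time $s$, the coordinate $x_1$ increases by $L$ before returning to its value at time $s$. Take a level $a$ with $X_0\cdot e_1<a<X_t\cdot e_1-L$. The last passage at $a$ before the first arrival at $a+L$ is a time $s<t$ with $\chi_s=1$. Integrating over $a$,
\[
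\big(J[0,t]-L\big)^+\le\int_0^t(V_s\cdot e_1)^+\chi_s\,ds .
\]
By stationarity, the right-hand side has mean $t\,T(L)/|S|$. The choice $L=\sqrt t$ and isotropy give \eqref{mainP}. Finally, $X_t/t$ converges almost surely by Birkhoff's theorem, and the limit is zero by \eqref{mainP}.
\end{proof}

\section{Appendix: One collision}

\subsection{Proof of Lemma \ref{coll}.}
Let $n=(v+v')/|v+v'|$. Then $n\cdot v=n\cdot v'=|v+v'|/2>0$ and $v-2(n\cdot v)n=-v'$. The tangent plane at $x$ separates the ball from the two half-lines, which proves the first claim.

The map $(s,n)\mapsto x_0+sv+rn$, with $n\cdot v>0$, is a bijection onto the open cylinder of radius $r$ around the line, and $dy=r^{d-1}(n\cdot v)\,ds\,dn$. The map $n\mapsto v'=2(n\cdot v)n-v$ doubles the polar angle measured from $v$. It is therefore injective, with $dv'=2^{d-1}(n\cdot v)^{d-2}\,dn$. This gives \eqref{dy}.

If $v$ and $v'$ lie in the same orthant, then $1/\sqrt2\le|v+v'|/2\le1$, and so $b(v,v')\ge(r/2)^{d-1}/\sqrt2$. Keep only these pairs. The Cauchy--Schwarz inequality, first over the $2^d$ orthants and then over $x\in U$, gives \eqref{CS} with $b_0=2^{-d}(r/2)^{d-1}/\sqrt2$. \qed

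\subsection{Proof of Proposition \ref{AB} for Example 2.}
By symmetry it is enough to consider $e_1$. Follow a state $\xi$ with $q\in\Gamma$ among the fixed discs only. While $x_1<R$, it stays in $C_0$ and can hit only the two discs centered on the wall. At such a collision the outer normal $n$ has $n_1=x_1/R\ge0$, and $v_1$ increases by $2|v\cdot n|\,n_1$. Thus $v_1$ is nondecreasing and the particle reaches $\{x_1=R/2\}$.

We claim that $v_1\ge c:=R/24$ from the moment when $x_1=R/4$. Otherwise the passage from $x_1=R/8$ to $x_1=R/4$ lasts longer than $3$, with $|v_2|>0.99$ throughout. It then contains a collision, at which $1/8\le n_1\le1/4$ and $|v\cdot n|>0.9$. This collision raises $v_1$ by more than $0.2$, a contradiction.

Consecutive collisions take place on different discs, at distance at least $1-2R$. So the passage from $x_1=R/4$ to $x_1=R/2$ contains a straight piece of length $\ell:=\min(R/8,1-2R)$. We take the first one.

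Choose $\delta>0$ with $4\sqrt{2R\delta+\delta^2}\le\ell/6$. A segment that does not enter a disc of radius $R$ is within distance $\delta$ of it along a length at most $2\sqrt{2R\delta+\delta^2}$. Call {\it free} the phase points of the middle third of our piece that are at distance more than $\delta$ from both discs. They occupy a time at least $\ell/6$.

Let $2r<\min(\delta,R/4,c\ell/3)$. Any disc of radius $r$ through the position of a free point lies in $C_0$ and misses the fixed discs. It also misses the part of the trajectory before the straight piece, because $x_1$ has increased by at least $c\ell/3$ since then.

Set $H(x,v):=h(\xi)$ if $(x,v)$ is a free point of the trajectory of $\xi$, and $H:=0$ otherwise. Liouville's theorem gives $\iint H\,dx\,dv\ge(\ell/6)\int h\,d\mu$. Suppose that $(x,v)$ and $(x,v')$ are free points coming from $\xi$ and $\xi'$, and that the impurity of $C_0$ is the disc of Lemma \ref{coll}. Then the particle entering at $\xi$ hits the impurity for the first time at $x$ and retraces the path of $\xi'$, so that $\cR\xi=\xi'$. The center of the impurity has density at least $p$ on its range. By \eqref{dy} and \eqref{CS} with $U=C_0$,
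\[
\cB(h,h)\ge p\int_{C_0}\iint b(v,v')H(x,v)H(x,v')\,dv\,dv'\,dx\ge p\,b_0\Big(\frac\ell6\Big)^2\Big(\int_{\Sigma_F}h\,d\mu\Big)^2 .
\]
This is (B). \qed

\end{document}
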